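\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\sh}{{\mathsf h}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\vmu}{{\vec\mu}}
\newcommand{\ve}{\varepsilon}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Nek}{\mathrm{Nek}}
\newcommand{\pert}{\mathrm{pert}}
\newcommand{\ex}{\mathrm{ex}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Curve Counting and Instanton Counting on Compact Threefolds]
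{Curve Counting and Instanton Counting on Compact Calabi-Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective Calabi-Yau threefold which resolves a rational curve of
$A_{N-1}$ singularities with $N_f$ points of generic enhancement. We prove that the
Gromov-Witten partition function of $X$ is exactly a five-dimensional $SU(N)$
instanton sum with $N_f$ flavours and a Wilson loop insertion. We deduce the geometric
engineering conjecture for $X$: when $N_f\le 2N$, the field theory limit of its curve
counts is Nekrasov's free energy, in every genus and for every instanton number.
The rest of $X$ enters only through the gauge coupling, which we compute when $N_f<2N$.
\end{abstract}
\maketitle

\section{Introduction}

Geometric engineering predicts that the curves in a Calabi-Yau threefold know about
instantons on $\bC^2$. The prediction was first made for compact threefolds.
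Kachru, Klemm, Lerche, Mayr and Vafa \cite{KKLMV} recovered Seiberg-Witten theory from
the mirrors of certain $K3$ fibrations, in a limit in which gravity decouples. It was
then argued in \cite{KLMVW, KKV} that the mechanism is general. A threefold which
resolves a rational curve of $A_{N-1}$ singularities should produce $SU(N)$ gauge
theory in this limit, whatever the rest of it looks like. Nekrasov \cite{Nek} computed
the gauge theory side and extended the prediction to all genera. His partition
function, with $N_f$ flavours, is
\begin{equation}\label{eqn:Nek}
\begin{split}
Z^{\Nek}(\fq)&=\sum_{\mu^1,\dots,\mu^N}\fq^{\sum_l|\mu^l|}\,
\frac{\prod_{l=1}^N\prod_{\square\in\mu^l}\prod_{f=1}^{N_f}(a_l-m_f+\hbar\, c(\square))}
{\prod_{k,l=1}^N\prod_{h\in\sh(\mu^k,\mu^l)}(a_k-a_l+\hbar h)}\\
&=\exp\sum_{g\ge0,\,k\ge1}(-\hbar^2)^{g-1}\fq^k\cF^{\Nek}_{g,k}(a,m).
\end{split}
\end{equation}
Here the $\mu^l$ are partitions, $c(\square)$ is the content of a box, and
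$\sh(\mu,\nu)$ is the multiset of relative hook lengths recalled in Section \ref{sec:Inst}.

The prediction has been proved when the threefold is replaced by its noncompact toric
model. Iqbal and Kashani-Poor \cite{IK1, IK2} reduced this case to identities of Schur
functions, which were proved by Zhou \cite{Zho} and by Eguchi and Kanno \cite{EK}.
Flavours were treated in \cite{IK3}, and the topological vertex \cite{AKMV}, on which
these works rest, was established in \cite{LLLZ, MOOP}. The recent work on the refined
correspondence \cite{HS, Zha} also concerns local geometries.

Much less is known for compact threefolds. Buelles and Moreira \cite{BM} proved
rationality and a Weyl symmetry for the curve counts of a Calabi-Yau threefold
containing a geometrically ruled surface. The form of the poles and the limiting
behaviour predicted in \cite{KKV} are stated there as an expectation, and proved for
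local Hirzebruch surfaces. On the physical side, Huang, Katz, Klemm and Wang
\cite{HKKW} proposed that the partition function of a compact elliptic threefold is a
linear combination of Wilson loops of a gauge theory.

In this paper we prove the prediction for compact threefolds. Let $X$ be a smooth
complex projective threefold with trivial canonical bundle. Let $\pi:X\to\bar X$ be a
birational morphism onto a normal projective threefold, which is an isomorphism outside
a smooth rational curve $C\subset\bar X$. We assume that along $C$ the threefold
$\bar X$ is analytically the hypersurface $z_1z_2=z_3^N$ in $\bC^4$, except at
$N_f\ge0$ \emph{special points}, where it is $z_1z_2=z_3^Nz_4$. Here $N\ge2$ and $C$ is
the $z_4$-axis. Let $N_1(X)$ be the lattice of curve classes modulo numerical
equivalence; we count $0$ as effective. Set
$$Z_X=\exp\sum_{g\ge0}\sum_{\beta\ne0}(-\hbar^2)^{g-1}\GW_{g,\beta}\,Q^\beta ,$$
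and let $Z'_X$ be the same expression with the sum restricted to $\pi_*\beta\neq0$.

Let $E_1,\dots,E_{N-1}$ be the exceptional divisors. Call $\beta$ \emph{dominant} if
$\beta\cdot E_i\ge0$ for all $i$. In Sections \ref{sec:Geom} and \ref{sec:Inst} we
attach to $X$ Coulomb parameters $x_l=Q^{\ve_l}$, masses $y_f=Q^{\theta_f}$, an
instanton parameter $Q^B$ and a level $\lambda\in\bZ$. They define an explicit sum
$\langle\,\cdot\,\rangle$ over $N$-tuples of partitions, which computes equivariant
Euler characteristics on the moduli spaces of $SU(N)$ instantons. Each dominant class
$\beta$ defines a tautological insertion $W^\beta$, a Wilson loop.

\begin{theorem}\label{thm:Main}
There are unique rational numbers $S_{g,\beta}$ such that
$$Z'_X=\Big\langle\exp\sum_{g\ge0}\sum_\beta(-\hbar^2)^{g-1}S_{g,\beta}\,W^\beta\Big\rangle .$$
Here $\beta$ runs over dominant classes with $\pi_*\beta$ nonzero and effective, and
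only finitely many $\beta$ occur for each value of $\pi_*\beta$.
\end{theorem}

This is an expansion of the kind proposed in \cite{HKKW}, in the unrefined case. Its
right-hand side is an instanton sum with a deformed prepotential, in the spirit of
\cite{LMN}. For a nonzero effective class $\gamma$ on $\bar X$, put
$$\cF_{g,\gamma}=\sum_{\pi_*\beta=\gamma}\GW_{g,\beta}\,Q^\beta .$$

\begin{corollary}\label{cor:Poles}
Let $n$ be the largest integer such that $\gamma-n[C]$ is effective. Then
$\cF_{g,\gamma}$ is the expansion of a rational function which is symmetric in
$x_1,\dots,x_N$. It is a Laurent polynomial if $n=0$. If $n\ge1$, it becomes a Laurent
polynomial after multiplication by $\prod_{k<l}(1-x_l/x_k)^{4n+2g-2}$.
\end{corollary}

For a complex divisor class $\xi$ on $X$, let $\cF_{g,\gamma}(\xi)$ be the value of
this function at $Q^\beta=e^{-\xi\cdot\beta}$. Put $a_l=\xi\cdot\ve_l$ and
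$m_f=\xi\cdot\theta_f$. In the field theory limit the curves contracted by $\pi$ and
the string coupling are of size $\epsilon$, while $C$ has volume
$(2N-N_f)\log(1/\epsilon)+O(1)$.

\begin{theorem}[Geometric engineering]\label{thm:Limit}
Suppose $N_f\le2N$, and let $\delta$ be a nef $\bQ$-divisor on $\bar X$ with
$\delta\cdot C=2N-N_f$. There are polynomials $P_{g,\gamma}(\xi)$ of degree at most
$2-2g$ (so zero for $g\ge2$), and a series $\Delta$ in formal variables $t^\gamma$
with no constant term, such that for all $g\ge0$ and all $\xi$ with distinct $a_l$,
$$\sum_{\gamma\ne0}t^\gamma\lim_{\epsilon\to0^+}\epsilon^{2g-2+\delta\cdot\gamma}
\big(\cF_{g,\gamma}(\epsilon\xi)-P_{g,\gamma}(\epsilon\xi)\big)
=\sum_{k\ge1}\fq^k\cF^{\Nek}_{g,k}(a,m),$$
where $\fq=(-1)^\lambda t^{[C]}e^{-\Delta}$. If $N_f<2N$, then
\begin{equation}\label{eqn:Delta}
\Delta=\frac12\sum_{\pi_*\beta\ne0,\ \delta\cdot\pi_*\beta=0}
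\GW_{0,\beta}\,(E_1\cdot\beta)^2\,t^{\pi_*\beta}.
\end{equation}
\end{theorem}

For $g=0$ the limit is the instanton part of the Seiberg-Witten prepotential, by
\cite{NO, NY}. The series $\Delta$ is the threshold correction to the gauge coupling.
The limit is taken coefficient by coefficient, and we make no claim about the
convergence of the sum over $\gamma$. We do not treat singularities of types $D$ and
$E$, nor the enhancements in \cite{KKLMV} which do not come from a contraction.

The proof does not compute the invariants of $X$. We degenerate $X$ to the normal cone
of one surface $E_i$ at a time. A dimension count places $Z_X$ in a linear space of
series $\cV_i$ which depends only on $E_i$, and in which every lowest term $Q^\beta$
has $\beta\cdot E_i\ge0$. The same degeneration, applied to toric models with extra
heavy flavours, shows that all instanton sums lie in $\cV_i$ too. So the lowest term
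of a difference is dominant, and it can be cancelled by a Wilson loop.

Dimension counts of this type go back to Li and Ruan \cite{LR}. The use of heavy
flavours to produce Wilson loops is taken from physics \cite{HLW}. Wilson loops of a
single local surface have been expressed by Guo, Wang and Wu as Gromov-Witten
invariants with point insertions (see \cite[\S6.1]{GZ}), and our series $I_d^\Sigma$
are relative versions of these.

Sections \ref{sec:Geom} and \ref{sec:Inst} set up the geometry and the instanton sums.
Section \ref{sec:Toric} treats the toric models, and Section \ref{sec:Deg} the spaces
$\cV_i$. Theorem \ref{thm:Main} is proved in Section \ref{sec:Wilson}.
In Section \ref{sec:Conj} we prove Corollary \ref{cor:Poles} and
Theorem \ref{thm:Limit}, and work out the STU model.

\section{Preliminary Results on the Resolution}\label{sec:Geom}

\subsection{The exceptional divisors}

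Near an ordinary point of $C$, the map $\pi$ is the product of a disc with the minimal
resolution of the $A_{N-1}$ surface singularity. At a special point $\bar X$ is toric,
and its polygon has vertices $(0,0)$, $(0,N)$, $(1,0)$, $(1,1)$. This polygon has $N+1$
unimodular triangulations, distinguished by the vertex $(0,j)$ opposite to the edge
$[(1,0),(1,1)]$. They give all crepant resolutions of the germ, because any two are
connected by flops \cite{Kol} and a flop of a toric resolution is toric.

Since $C$ is simply connected, the exceptional divisors form a chain
$E_1,\dots,E_{N-1}$ of smooth rational surfaces fibred over $C$. Let $j_f$ be the value
of $j$ at the $f$-th special point, where $E_i$ corresponds to $(0,i)$. Let $F_i$ be
the class of a fibre of $E_i$. The numbers $-F_i\cdot E_k$ form the Cartan matrix of
type $A_{N-1}$. Define $\ve_1,\dots,\ve_N\in N_1(X)_\bQ$ by
$$\ve_1+\dots+\ve_N=0,\qquad \ve_{i+1}-\ve_i=F_i .$$
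Then $\ve_l\cdot E_i=\delta_{l,i}-\delta_{l,i+1}$. Let $\Gamma$ be the lattice generated
by $N_1(X)$ and $\ve_1$. A class in $\Gamma$ is \emph{neutral} if its intersection with
every $E_i$ is zero. Each $\beta\in\Gamma$ can be written as
\begin{equation}\label{eqn:Perp}
\beta=\beta^\perp+\sum_{i=1}^{N-1}(\beta\cdot E_i)(\ve_1+\dots+\ve_i),
\qquad \beta^\perp\text{ neutral}.
\end{equation}
The triangulation shows that the fibre of $\pi$ over the $f$-th special point is a
chain of $N$ rational curves. Their classes are the successive differences in the list
\begin{equation}\label{eqn:List}
\ve_1,\ \dots,\ \ve_{j_f},\ \theta_f,\ \ve_{j_f+1},\ \dots,\ \ve_N
\end{equation}
for a neutral class $\theta_f$. We put $x_l=Q^{\ve_l}$ and $y_f=Q^{\theta_f}$.

\subsection{Rings of series}

Let $\bK=\bQ((\hbar^2))$. Fix an ample divisor $H$ on $X$, and let $\bar H$ be the
pull-back of an ample divisor on $\bar X$. By the \emph{degree} of $\beta$ we mean
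$\bar H\cdot\beta$.

Let $\cR$ be the ring of series $\sum_{\beta\in\Gamma}c_\beta Q^\beta$, $c_\beta\in\bK$,
whose support has the following two properties. First, $\pi_*\beta$ is effective for
all $\beta$ in the support. Second, for all $d$ and $c$ the support contains only
finitely many $\beta$ with $\bar H\cdot\beta\le d$ and $H\cdot\beta\le c$. Every series
supported on effective classes of $X$ lies in $\cR$.

A \emph{lowest class} of a nonzero element of $\cR$ is a class in its support for which
$(\bar H\cdot\beta,H\cdot\beta)$ is lexicographically minimal. Multiplication by a
series of the form $1+(\text{terms with nonzero effective classes})$ does not change
the lowest classes.

Let $R_+=\sum_i\bZ_{\ge0}F_i$. A series in $\cR$ is \emph{tame} if, in each degree, its
support lies in finitely many translates of $R_+$. Tame series form a subring.
A translate of $R_+$ contains only finitely many dominant classes, because the divisor
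$\sum_i i(N-i)E_i$ has intersection $-2$ with every $F_k$.

\subsection{Flops}

A flop identifies the lattices $N_1$ of its two sides, and preserves the $E_i$ and $F_i$.

\begin{lemma}\label{lm:Flop}
Let $D$ be a divisor with $D\cdot F_i\ge0$ for all $i$. There is a sequence of flops
over $\bar X$, ending in a projective crepant resolution on which $D+k\bar H$ is nef
for some $k$. These flops do not change $Z'_X$.
\end{lemma}

\begin{proof}
As $\pi$ is birational, $D$ is linearly equivalent over $\bar X$ to an effective divisor
$D'$. Run the minimal model program over $\bar X$ for $X$ with a small multiple of $D'$
as boundary \cite{KM}. A divisorial step would contract the general fibre of some $E_i$,
which is impossible since $D\cdot F_i\ge0$. Hence all steps are flops. They preserve
smoothness \cite{Kol}, and at the end $D$ is relatively nef. By the relative base point
free theorem \cite[Theorem 3.24]{KM} it is relatively semiample, so $D+k\bar H$ is nef
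for large $k$. By \cite[Corollary A.1]{LR}, a flop preserves $\GW_{g,\beta}$ for all $g$
and all $\beta$ which are not multiples of a flopped curve. This includes all $\beta$
with $\pi_*\beta\ne0$.
\end{proof}

\begin{corollary}\label{cor:Tame}
The series $Z'_X$ is tame.
\end{corollary}

\begin{proof}
For $D$ as in the lemma, $D\cdot\beta\ge-k\bar H\cdot\beta$ on the support of $Z'_X$.
Apply this, with both signs, to a basis of the divisors orthogonal to all $F_i$. It
follows that in each degree the support meets only finitely many cosets of
$\sum_i\bZ F_i$. Now apply it to $\bQ$-divisors dual to the $F_i$. It follows that in
each coset the support lies in a translate of $R_+$.
\end{proof}

Next apply the lemma to $D=-\sum_i i(N-i)E_i$. This divisor satisfies
$D\cdot\ve_1<0<D\cdot\ve_N$ and $D\cdot\theta_f=0$. On a model where it is relatively
nef, \eqref{eqn:List} forces
\begin{equation}\label{eqn:Bal}
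1\le j_f\le N-1\qquad\text{for all } f.
\end{equation}
Our results concern only $Z'_X$, so \emph{we assume \eqref{eqn:Bal} from now on}.
We number the special points so that $j_1\le j_2\le\cdots$.

\subsection{Sections}

Put $n_i=\#\{f:j_f=i\}$ and $s_l=\#\{f:j_f<l\}$. The surface $E_i$ has $n_i$ reducible
fibres. Each consists of two $(-1)$-curves, of classes
$$e_f=\theta_f-\ve_i,\qquad e'_f=\ve_{i+1}-\theta_f\qquad(j_f=i).$$
For $2\le l\le N-1$ the curve $B_l=E_{l-1}\cap E_l$ is a section of both surfaces. It
meets the $e_f$ in $E_l$ and the $e'_f$ in $E_{l-1}$. If $N=2$, we choose a section
$B_2$ of $E_1$, and choose the signs of the $\theta_f$ so that $B_2$ meets the $e'_f$.
Let $b_{i+1}$ be the self-intersection of $B_{i+1}$ in $E_i$.

For $2\le i\le N-2$ we have in $H_2(E_i)$
\begin{equation}\label{eqn:Sections}
B_{i+1}=B_i+\sum_{j_f=i}e_f+b_{i+1}F_i,
\end{equation}
as one sees by intersecting with $F_i$, the $e_f$ and $B_{i+1}$. We define
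$B_1\in H_2(E_1)$ by the same formula. For $N\ge3$ we also use it to define
$B_N\in H_2(E_{N-1})$, with $b_N=-n_{N-1}-(B_{N-1}^2)_{E_{N-1}}$; then $B_N^2=b_N$.
The classes $B_1$ and $B_N$ need not be effective.

In each $E_i$ we now have $B_i\cdot B_{i+1}=0$ and $B_i^2=-b_{i+1}-n_i$. By adjunction,
$B_i\cdot E_i=b_{i+1}+n_i-2$. For $i\ge2$ this number is also the self-intersection
$b_i$ of $B_i$ in $E_{i-1}$. Putting $b_1=B_1\cdot E_1$, we obtain
\begin{equation}\label{eqn:b}
b_l=b_1+2(l-1)-s_l\qquad(1\le l\le N).
\end{equation}
Define the instanton class and the level by
$$B=B_1-b_1\ve_1+\sum_f\theta_f,\qquad \lambda=b_1+N-N_f .$$
The class $B$ is neutral, and $\pi_*B=[C]$. Induction on $l$, using
\eqref{eqn:Sections} and \eqref{eqn:b}, gives
\begin{equation}\label{eqn:Bl}
B_l=B+(b_l+1)\ve_l+\sum_{k>l}\ve_k-\sum_{k<l}\ve_k-\sum_{j_f\ge l}\theta_f .
\end{equation}

\section{Preliminary Results on Instanton Sums}\label{sec:Inst}

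\subsection{Partitions}

Put $q=e^{-\hbar}$ and $[n]=q^{n/2}-q^{-n/2}$. The box $(i,j)$ of a partition $\mu$ has
content $c=j-i$. We write
$$\kappa_\mu=2\sum_{\square\in\mu}c(\square),\qquad
\phi_\mu(q)=1+[1]^2\sum_{\square\in\mu}q^{c(\square)} .$$
The multiset $\sh(\mu,\nu)$ consists of the integers $\mu_i+\nu^t_j-i-j+1$ for
$(i,j)\in\mu$, and the integers $-(\nu_i+\mu_j^t-i-j+1)$ for $(i,j)\in\nu$. One has
(\cite[Theorem 2.11]{NY}; compare \cite[\S5]{Zho})
$$\phi_\mu(q)\phi_\nu(q^{-1})=1+[1]^2\sum_{h\in\sh(\mu,\nu)}q^h .$$
Hence $\sh(\nu,\mu)=\sh(\mu^t,\nu^t)=-\sh(\mu,\nu)$, the elements of $\sh(\mu,\nu)$ have
sum $(\kappa_\mu-\kappa_\nu)/2$, and $\sh(\mu,\emptyset)$ consists of the contents of
$\mu$. Define
\begin{gather*}
\cN_{\mu\nu}(z)=\prod_{h\in\sh(\mu,\nu)}(1-zq^h),\qquad
M(z)=\exp\Big(-\sum_{n\ge1}\frac{z^n}{n[n]^2}\Big),\\
\{\mu,\nu\}_z=\exp\Big(-\sum_{n\ge1}\frac{z^n}{n[n]^2}\,\phi_\mu(q^n)\phi_\nu(q^{-n})\Big)
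=M(z)\,\cN_{\mu\nu}(z).
\end{gather*}
Then
\begin{equation}\label{eqn:Flip}
\cN_{\nu\mu}(z^{-1})=(-z)^{-|\mu|-|\nu|}q^{-(\kappa_\mu-\kappa_\nu)/2}\cN_{\mu\nu}(z).
\end{equation}

\subsection{Instanton sums and Wilson loops}

Let $\vmu=(\mu^1,\dots,\mu^N)$ and $|\vmu|=\sum_l|\mu^l|$. For a box of $\mu^l$ write
$\chi_\square=x_lq^{c(\square)}$. Define
\begin{equation}\label{eqn:w}
w_\vmu=\frac{\prod_{l}\prod_{\square\in\mu^l}
\big(Q^B(-\chi_\square)^\lambda\prod_f(1-\chi_\square/y_f)\big)}
{\prod_{k,l}\cN_{\mu^k\mu^l}(x_k/x_l)},
\qquad p_n(\vmu)=\sum_{l}x_l^n\phi_{\mu^l}(q^n).
\end{equation}
For a polynomial $\Phi$ in $p_1,p_2,\dots$ with coefficients in $\bK$, set
$$\langle\Phi\rangle=\sum_\vmu w_\vmu\,\Phi(\vmu),$$
expanded in powers of the $Q^{F_i}$. Replacing $q$ by $q^{-1}$ amounts to transposing
all $\mu^l$, so the coefficients lie in $\bK$. The series $\langle\Phi\rangle$ is tame,
and its part of degree zero is $\Phi(\emptyset)$.

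Let $W_i$ be the polynomial in $p_1,\dots,p_i$ which expresses the $i$-th elementary
symmetric function in terms of power sums. For a dominant class $\beta$ define
$$W^\beta=Q^{\beta^\perp}\prod_{i=1}^{N-1}W_i^{\,\beta\cdot E_i}.$$
Neutral monomials are treated as scalars inside $\langle\,\cdot\,\rangle$. Clearly
$W^\beta W^{\beta'}=W^{\beta+\beta'}$. By \eqref{eqn:Perp}, $W^\beta(\emptyset)$ is a
Laurent polynomial of the form
\begin{equation}\label{eqn:Lead}
W^\beta(\emptyset)=Q^\beta\big(1+\text{terms with classes in }R_+\setminus\{0\}\big).
\end{equation}

These sums have the following meaning. The tuples with $|\vmu|=n$ are the torus fixed
points on the moduli space of framed torsion-free sheaves on $\bP^2$ of rank $N$ with
$c_2=n$ \cite{NY}. The $\chi_\square$ are the weights of the tautological bundle, and
the denominator of $w_\vmu$ comes from the tangent space. The character of the derived
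fibre $\cU$ of the universal sheaf at the origin is $p_1$, so $W_i$ is that of
$\Lambda^i\cU$. When $N_f=\lambda=0$, the sum $\langle1\rangle$ is the series of
equivariant $\hat A$-genera studied in \cite{Nek, Zho}.

Finally, define
$$Z_{\pert}=\prod_{k<l}M(x_l/x_k)^{-2}\,\prod_f\Big(\prod_{l\le j_f}M(y_f/x_l)
\prod_{l>j_f}M(x_l/y_f)\Big).$$
Each argument of $M$ here is the monomial of a chain of curves in one fibre of $\pi$.

\begin{lemma}\label{lm:w}
We have
\begin{equation}\label{eqn:Vertex}
\begin{split}
Z_{\pert}\,w_\vmu=&\prod_l\frac{\big((-1)^{b_l+1}Q^{B_l}\big)^{|\mu^l|}
q^{(b_l+1)\kappa_{\mu^l}/2}}{\cN_{\mu^l\mu^l}(1)}\;
\prod_{k<l}\{\mu^l,\mu^k\}^{-2}_{x_l/x_k}\\
&\cdot\prod_f\Big(\prod_{l\le j_f}\{\emptyset,\mu^l\}_{y_f/x_l}
\prod_{l>j_f}\{\mu^l,\emptyset\}_{x_l/y_f}\Big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{eqn:w}, apply \eqref{eqn:Flip} to $\cN_{\mu^k\mu^l}(x_k/x_l)$ for $k<l$. Also
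write $1-\chi_\square/y_f=(-\chi_\square/y_f)(1-y_f/\chi_\square)$ when the box lies in
$\mu^l$ with $l\le j_f$. This produces the braces in \eqref{eqn:Vertex}, and each box of
$\mu^l$ carries the monomial
$$Q^B(-\chi_\square)^\lambda\prod_{k<l}\Big(-\frac{\chi_\square}{x_k}\Big)
\prod_{k>l}\Big(-\frac{x_k}{\chi_\square}\Big)
\prod_{j_f\ge l}\Big(-\frac{\chi_\square}{y_f}\Big).$$
The exponent of $-\chi_\square$ is $\lambda+2l-N-1+N_f-s_l$, which is $b_l+1$ by
\eqref{eqn:b}. By \eqref{eqn:Bl} the monomial is therefore
$(-1)^{b_l+1}Q^{B_l}q^{(b_l+1)c(\square)}$.
\end{proof}

\section{Results on Toric Models}\label{sec:Toric}

\subsection{The threefolds $U_r$}

Fix $r\ge0$. Consider the lattice points
$$v=(-1,-b_1),\qquad v_i=(0,i)\ \ (0\le i\le N),\qquad u_k=(1,k)\ \ (-r\le k\le N_f).$$
The \emph{left strip} consists of the triangles $[v,v_{l-1},v_l]$. The \emph{right
strip} consists of triangles of three kinds:
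\begin{itemize}
\item $N$ colour triangles $[v_{l-1},v_l,u_{s_l}]$, labelled $\ve_l$;
\item $N_f$ flavour triangles $[v_{j_f},u_{f-1},u_f]$, labelled $\theta_f$;
\item $r$ probe triangles $[v_0,u_{-a},u_{1-a}]$, $1\le a\le r$.
\end{itemize}
We order the triangles in each strip from bottom to top. The cones over all these
triangles define a smooth toric Calabi-Yau threefold $U_r$. It is quasi-projective,
since the triangles are part of a regular triangulation. Their union need not be convex.

The compact toric divisors $D_1,\dots,D_{N-1}$ correspond to $v_1,\dots,v_{N-1}$. The
compact toric curves are the curves $B_l$ dual to the edges $[v_{l-1},v_l]$, and one
chain in each strip. The curves of the left chain are fibres of the $D_i$. By
\eqref{eqn:b}, the curve $B_l$ has normal bundle $\cO(b_l)\oplus\cO(-2-b_l)$, and its
self-intersection in $D_{l-1}$ is $b_l$.

The class $B_1$ and the curves of the right chain form a basis of $H_2(U_r,\bZ)$. Let
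$\zeta_a$ be the class of the chain joining the $a$-th probe triangle to $\ve_1$. Then
$$H_2(U_r,\bZ)=H_2(U_0,\bZ)\oplus\bigoplus_a\bZ\zeta_a .$$
Define $\varphi:H_2(U_r,\bZ)\to\Gamma$ as follows. It sends $B_1$ to $B_1$, a curve of
the right chain of $U_0$ to the label of its upper triangle minus that of its lower
triangle, and each $\zeta_a$ to $\ve_1$. One checks on these generators that
\begin{equation}\label{eqn:Charge}
\varphi(\beta)\cdot E_i=\beta\cdot D_i .
\end{equation}

\begin{lemma}\label{lm:Def}
The surfaces $D_i$ and $E_i$ are deformation equivalent, and the resulting
identification $H_2(D_i)=H_2(E_i)$ can be chosen compatible with $\varphi$. Moreover
$\varphi(B_l)=B_l$ for all $l$.
\end{lemma}

\begin{proof}
For $j_f=i$, let $e_f\in H_2(D_i)$ be the class of the chain from $\ve_i$ to $\theta_f$.
Both $D_i$ and $E_i$ are $n_i$-fold blow-ups of Hirzebruch surfaces with exceptional
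classes $e_f$; for $D_i$ the points are infinitely near. In both cases $B_{i+1}$ is
pulled back from the Hirzebruch surface, has degree one on the fibres, and has square
$b_{i+1}$. So the two Hirzebruch surfaces have the same parity. They are deformation
equivalent in a way which preserves the fibre class, and hence $B_{i+1}$. Iterated
blow-ups are parametrized by a connected space, so we obtain a deformation which
preserves $F_i$, $B_{i+1}$ and the $e_f$. Relation \eqref{eqn:Sections} holds on $D_i$
as on $E_i$. Thus $\varphi(B_l)=B_l$ by induction on $l$, and the compatibility follows.
\end{proof}

\subsection{The partition function of $U_r$}

Let $T$ be the two-dimensional torus preserving the holomorphic volume form of $U_r$.
Every compact $T$-invariant curve is a union of compact toric curves. Hence $Z_{U_r}$
is defined by $T$-localization, even when the moduli spaces are not compact. By
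\cite{LLLZ, MOOP} it is independent of the equivariant parameters and is given by the
topological vertex.

Let $\sP\subset H_2(U_r,\bZ)$ be the monoid generated by the $\zeta_a$, the $B_l$, and
those classes in $H_2(D_i)=H_2(E_i)$, $1\le i\le N-1$, which are effective on both
surfaces. On series supported on $\sP$ we have a ring homomorphism
$$\varphi_*:\bK[[\sP]]\longrightarrow\cR[[\tau_1,\dots,\tau_r]],\qquad
Q^{\beta+\sum k_a\zeta_a}\longmapsto Q^{\varphi(\beta+\sum k_a\zeta_a)}\prod_a\tau_a^{k_a},$$
where $\beta\in H_2(U_0,\bZ)$. To see that it is defined, fix the $k_a$ and a bound on
the degree. This bounds the number of summands $B_l$. A bound on the intersection with
$H$ then leaves finitely many choices for the effective classes on the $E_i$.

\begin{proposition}\label{prop:Toric}
There is a factorization $Z_{U_r}=Z_{\ex}\,\hat Z_r$ with the following properties.
The series $Z_{\ex}$ is supported on classes orthogonal to all $D_i$. The series
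$\hat Z_r$ is supported on $\sP$, the coefficients of $\log\hat Z_r$ lie in
$\hbar^{-2}\bQ[[\hbar^2]]$, and
\begin{equation}\label{eqn:Probe}
\varphi_*\hat Z_r=Z_{\pert}\Big\langle
\exp\Big(-\sum_{n\ge1}\frac{\tau_1^n+\dots+\tau_r^n}{n[n]^2}\,p_n\Big)\Big\rangle .
\end{equation}
\end{proposition}

\begin{proof}
In the topological vertex formula, fix the partition $\mu^l$ on each $B_l$. What remains
is a sum along each of the two strips. These sums are evaluated in \cite[\S2.2]{IK3};
the case without flavours is \cite[Theorem 8.1]{Zho}. In our notation the result is as
follows.

The two triangles adjacent to $[v_{l-1},v_l]$ carry $\mu^l$, and all others carry
$\emptyset$. Each pair of triangles in one strip contributes $\{\mu,\nu\}_z^{\pm1}$. Here
$\mu$ belongs to the upper triangle, $\nu$ to the lower one, and $z$ is the monomial of
the chain joining them. The exponent is $-1$ if their vertical edges lie on the same
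side of the strip, and $+1$ otherwise. In addition the two ends of $B_l$ contribute
Schur functions, with product $(-1)^{|\mu^l|}/\cN_{\mu^l\mu^l}(1)$. The gluing factor of
$B_l$ is
$$\big((-1)^{b_l}Q^{B_l}\big)^{|\mu^l|}q^{(b_l+1)\kappa_{\mu^l}/2}.$$
(The sign of the exponent of $q$ is a matter of orientation, and is the same for all
such edges. It can be read off from the formula for local $\bP^1\times\bP^1$ in
\cite[Theorem 6.1 and \S9.1]{Zho}, where $b_1=-2$ and $b_2=0$.)

Let $Z_{\ex}$ be the product over the pairs in the right strip containing no colour
triangle. It is a product of factors $M(z)^{-1}$ whose classes are orthogonal to the
$D_i$, and it does not depend on $\vmu$. All other factors are supported on $\sP$.
Under $\varphi_*$ they become the right-hand side of \eqref{eqn:Vertex}, multiplied by
$$\prod_{a,l}\{\mu^l,\emptyset\}_{\tau_ax_l}
=\exp\Big(-\sum_{n\ge1}\frac{\tau_1^n+\dots+\tau_r^n}{n[n]^2}\,p_n(\vmu)\Big).$$
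This proves \eqref{eqn:Probe}. Finally, $\log Z_{U_r}$ and $\log Z_{\ex}$ both have
coefficients in $\hbar^{-2}\bQ[[\hbar^2]]$.
\end{proof}

\section{Results on Degeneration along a Surface}\label{sec:Deg}

\subsection{The series $I_d^\Sigma$}

Let $\Sigma$ be a smooth projective rational surface. Let $\bP_\Sigma$ be the
$\bP^1$-bundle obtained by adding a divisor $\Sigma_\infty$ to the total space of
$K_\Sigma$. A curve class on $\bP_\Sigma$ is determined by its projection
$\eta\in H_2(\Sigma,\bZ)$ and its intersection number $d$ with $\Sigma_\infty$.

Consider the Gromov-Witten invariants of $\bP_\Sigma$ relative to $\Sigma_\infty$, with
possibly disconnected domains and no contracted connected components. Impose $d$ simple
contacts, each with a point condition. Sum these invariants over the genus and over
$\eta$, with weight $(-\hbar^2)^{g-1}Q^\eta$. The term with $\eta=0$ is nonzero, since
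its leading coefficient counts the $d$ fibres through the given points. Divide by this
term, and call the result $I_d^\Sigma$. Thus
\begin{equation}\label{eqn:I}
I^\Sigma_d=1+(\text{terms with nonzero effective classes of }\Sigma).
\end{equation}
These series have coefficients in $\bK$ and are invariant under deformations of $\Sigma$.

\begin{proposition}\label{prop:Deg}
Let $(Y,\Sigma)$ be $(X,E_i)$ or $(U_r,D_i)$. There are $A_\beta\in\bK$, indexed by the
effective classes $\beta$ of $Y$ with $\beta\cdot\Sigma\ge0$, such that
$$Z_Y=\sum_\beta A_\beta\,Q^\beta\,I^\Sigma_{\beta\cdot\Sigma}.$$
\end{proposition}

\begin{proof}
The normal bundle of $\Sigma$ is $K_\Sigma$. So the degeneration of $Y$ to the normal
cone of $\Sigma$ has special fibre $Y\cup\bP_\Sigma$, glued along $\Sigma=\Sigma_\infty$.
Apply the degeneration formula \cite{Li}. It writes $Z_Y$ as a sum of products of a
relative invariant of $(Y,\Sigma)$ in a class $\beta$ and a relative invariant of
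$(\bP_\Sigma,\Sigma_\infty)$ in a class $(\eta,d)$. Here $d=\beta\cdot\Sigma\ge0$, and
the total class is $\beta+\eta$. The contact orders form a partition of $d$, whose parts
carry dual basis elements of $H^*(\Sigma)$ on the two sides.

Suppose the partition has $k$ parts. Since $-K_{\bP_\Sigma}=2\Sigma_\infty$, the
relative moduli space of $\bP_\Sigma$ has virtual dimension $2d-d+k=d+k$. The
insertions have complex degree at most $2k$, and $k\le d$. So the invariant vanishes
unless $k=d$ and every insertion is the point class. The remaining terms give the
formula for $Y=X$.

For $Y=U_r$ the degeneration is $T$-equivariant, and we use the equivariant formula as
in \cite{MOOP}. The fixed loci are proper, so all terms are defined by localization. We
take a homogeneous basis of $H_T^*(\Sigma)$ lifting a basis of $H^*(\Sigma)$, and insert
it on the side of $\bP_\Sigma$. As $\bP_\Sigma$ is compact, its invariants are
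polynomials in the equivariant parameters. Their degree is at most $2k-(d+k)\le0$.
Hence the same terms survive, and they equal the nonequivariant invariants. This gives
the formula with $A_\beta$ depending rationally on the equivariant parameters. By
\eqref{eqn:I} the $A_\beta$ are determined recursively by $Z_Y$, so they lie in $\bK$.
\end{proof}

\subsection{The spaces $\cV_i$}

Let $\cV_i\subset\cR$ be the set of series
$$\sum_\beta A_\beta\,Q^\beta\,I^{E_i}_{\beta\cdot E_i},$$
where $\sum_\beta A_\beta Q^\beta$ is an element of $\cR$ supported on classes with
$\beta\cdot E_i\ge0$. Put $\cV=\bigcap_i\cV_i$. This is a vector space over $\bK$. It is
stable under multiplication by $Q^\beta$ whenever $\beta$ is neutral and $\pi_*\beta$ is
effective. Proposition \ref{prop:Deg} shows that $Z_X\in\cV$.

\begin{lemma}\label{lm:Lowest}
Every lowest class of a nonzero element of $\cV$ is dominant.
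\end{lemma}

\begin{proof}
By \eqref{eqn:I}, the series $\sum A_\beta Q^\beta I^{E_i}_{\beta\cdot E_i}$ and
$\sum A_\beta Q^\beta$ have the same lowest classes. So these classes satisfy
$\beta\cdot E_i\ge0$, and this holds for each $i$.
\end{proof}

\begin{proposition}\label{prop:InV}
For every $\Phi\in\bK[p_1,p_2,\dots]$ we have $Z_{\pert}\langle\Phi\rangle\in\cV$.
\end{proposition}

\begin{proof}
Fix $i$ and apply Proposition \ref{prop:Deg} to $(U_r,D_i)$. Since $Z_{\ex}$ is
supported on classes orthogonal to $D_i$, we may divide by it and obtain
$$\hat Z_r=\sum_{\beta\cdot D_i\ge0}\hat A_\beta\,Q^\beta\,I^{D_i}_{\beta\cdot D_i}.$$
By Lemma \ref{lm:Def} we have $I_d^{D_i}=I_d^{E_i}$. The classes in this series are thus
effective on both surfaces, so it is supported on $\sP$. The same is true of $\hat Z_r$.
Solving recursively for the $\hat A_\beta$, we see that they vanish for
$\beta\notin\sP$. Hence we may apply $\varphi_*$. By \eqref{eqn:Charge}, the coefficient
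of each monomial $\tau_1^{k_1}\cdots\tau_r^{k_r}$ in $\varphi_*\hat Z_r$ lies in $\cV_i$.

By \eqref{eqn:Probe} this coefficient is
$Z_{\pert}\langle G_{k_1}\cdots G_{k_r}\rangle$, where
$$\sum_{k\ge0}G_k\tau^k=\exp\Big(-\sum_{n\ge1}\frac{\tau^np_n}{n[n]^2}\Big).$$
Now $G_k$ is $-p_k/(k[k]^2)$ plus a polynomial in $p_1,\dots,p_{k-1}$. As $r$ is
arbitrary, the products $G_{k_1}\cdots G_{k_r}$ span $\bK[p_1,p_2,\dots]$.
\end{proof}

\section{The Wilson Loop Expansion}\label{sec:Wilson}

\subsection{The contracted curves}

\begin{lemma}\label{lm:Pert}
We have $Z_X=Z_{\pert}\,Z'_X$.
\end{lemma}

\begin{proof}
Let $Z_0=Z_X/Z'_X$. This is the part of $Z_X$ of degree zero. Suppose that
$Z_0\ne Z_{\pert}$, and let $\beta$ be a lowest class of $Z_0-Z_{\pert}$. Then $\beta$ is
a lowest class of $Z_X-Z_{\pert}\langle1\rangle\in\cV$, so it is dominant. It is also a
lowest class of $\log Z_0-\log Z_{\pert}$. Hence it is the class of a nonzero effective
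cycle in a single fibre of $\pi$.

Put $j=j_f$ if this is the $f$-th special fibre, and $j=1$ otherwise. By
\eqref{eqn:Bal} we can choose rational numbers
$\alpha_1<\dots<\alpha_j<0<\alpha_{j+1}<\dots<\alpha_N$ with sum zero. Let
$$D=\sum_{i=1}^{N-1}(\alpha_1+\dots+\alpha_i)E_i .$$
Then $D\cdot\ve_l=\alpha_l$ and $D\cdot\theta_f=0$. By \eqref{eqn:List}, $D$ is positive
on every component of the fibre, so $D\cdot\beta>0$. But all coefficients of $D$ are
negative, and $\beta$ is dominant. This is a contradiction.
\end{proof}

\subsection{The linear expansion}

Let $\mathcal A$ be the ring of formal sums $\sum A_\beta W^\beta$, $A_\beta\in\bK$, with
finitely many terms in each degree. Here $\beta\in N_1(X)$ is dominant and $\pi_*\beta$
is effective. The bracket $\langle\,\cdot\,\rangle$ extends to $\mathcal A$.

\begin{proposition}\label{prop:Linear}
There is a unique $\Phi\in\mathcal A$ with $Z'_X=\langle\Phi\rangle$. Its part of degree
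zero is $1$.
\end{proposition}

\begin{proof}
We construct $\Phi$ degree by degree, starting from $1$. Suppose that $\Psi$ is a finite
sum of Wilson loops such that
$$R=Z'_X-\langle\Psi\rangle$$
has no terms of degree less than $d$. By Lemma \ref{lm:Pert} and Proposition
\ref{prop:InV} we have $Z_{\pert}R\in\cV$. By Corollary \ref{cor:Tame} the part $R_d$ of
degree $d$ is supported on a finite union $\Omega$ of translates of $R_+$.

If $R_d\ne0$, let $\beta$ be a lowest class of $R_d$, with coefficient $A$. Then $\beta$
is a lowest class of $Z_{\pert}R$, and so it is dominant by Lemma \ref{lm:Lowest}.
Replace $\Psi$ by $\Psi+AW^\beta$. This does not affect degrees less than $d$, and it
subtracts $AW^\beta(\emptyset)$ from $R_d$. By \eqref{eqn:Lead} the term $Q^\beta$
disappears. The only other terms which change lie in $\Omega$ and have larger
intersection with $H$. Consequently no class is chosen twice when we repeat this step.
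Since $\Omega$ contains only finitely many dominant classes, we reach $R_d=0$ after
finitely many steps. All classes involved lie in $N_1(X)$, because by
\eqref{eqn:Vertex} the series $\langle W^\beta\rangle$ is supported on $\beta+N_1(X)$.

For uniqueness, suppose $\langle\Phi\rangle=0$ with $\Phi\ne0$. The part of $\Phi$ of
least degree then vanishes at $\vmu=\emptyset$. This is impossible, since the
$W^\beta(\emptyset)$ are linearly independent by \eqref{eqn:Lead}.
\end{proof}

\subsection{The genus expansion}

We say that a series has \emph{order at least $2k$} if all its coefficients lie in
$\hbar^{2k}\bQ[[\hbar^2]]$.

\begin{lemma}\label{lm:Cum}
Suppose that $S\in\mathcal A$ has order at least $-2$ and no terms of degree zero. Then
$\log\langle e^S\rangle$ has order at least $-2$.
\end{lemma}

\begin{proof}
Let $\langle\Phi_1;\dots;\Phi_k\rangle$ denote the cumulant, that is, the coefficient of
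$\sigma_1\cdots\sigma_k$ in $\log\langle\exp\sum_j\sigma_j\Phi_j\rangle$. For $k=0$ it is
$\log\langle1\rangle$. By Proposition \ref{prop:Toric}, the series
$$\log\Big\langle\exp\Big(-\sum_n\frac{\sigma_np_n}{n[n]^2}\Big)\Big\rangle$$
has order at least $-2$ when $\sigma_n=\tau_1^n+\dots+\tau_r^n$. The first $r$ power sums
are algebraically independent and $r$ is arbitrary, so the same holds for independent
variables $\sigma_n$. Since $[n]^2=n^2\hbar^2+\cdots$, we conclude that
$\langle p_{n_1};\dots;p_{n_k}\rangle$ has order at least $2k-2$.

Now let $\Phi_1,\dots,\Phi_k$ be nonconstant monomials in the $p_n$, with $k\ge1$. The
formula of Leonov and Shiryaev \cite{LS} writes $\langle\Phi_1;\dots;\Phi_k\rangle$ as a
sum over partitions of the set of all their factors. The partitions which occur are
those whose blocks connect the $k$ monomials, and each contributes the product of the
cumulants of its blocks. Connectedness gives $\sum_J(|J|-1)\ge k-1$, where $J$ runs over
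the blocks. So $\langle\Phi_1;\dots;\Phi_k\rangle$ has order at least $2k-2$. By
multilinearity this holds for all polynomials with rational coefficients. The lemma
follows from
$\log\langle e^S\rangle=\sum_{k\ge0}\frac1{k!}\langle S;\dots;S\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Let $\Phi$ be as in Proposition \ref{prop:Linear}, and put $S=\log\Phi\in\mathcal A$.
This is the unique element without terms of degree zero such that
$Z'_X=\langle e^S\rangle$. We must show that it has order at least $-2$.

Write $S_d$ for its part of degree $d$, and assume the claim for
$S_{<d}=\sum_{d'<d}S_{d'}$. Then $S_d(\emptyset)$ is the part of degree $d$ of
$$\log Z'_X-\log\langle e^{S_{<d}}\rangle .$$
By Lemma \ref{lm:Cum} it has order at least $-2$. By the triangularity \eqref{eqn:Lead},
so does $S_d$.
\end{proof}

\section{The Geometric Engineering Conjecture}\label{sec:Conj}

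Write $S=\sum_{g,\beta}(-\hbar^2)^{g-1}S_{g,\beta}W^\beta$. Theorem \ref{thm:Main} can be
restated as
\begin{equation}\label{eqn:Log}
\sum_{g\ge0}\sum_{\gamma\ne0}(-\hbar^2)^{g-1}\cF_{g,\gamma}
=S(\emptyset)+\log\sum_\vmu w_\vmu\,e^{S(\vmu)-S(\emptyset)} .
\end{equation}
Only finitely many $\vmu$ and $\beta$ contribute to a given $\gamma$.

\subsection{The poles}

\begin{proof}[Proof of Corollary \ref{cor:Poles}]
Since $p_n(\vmu)-p_n(\emptyset)$ is divisible by $\hbar^2$, the difference
$S(\vmu)-S(\emptyset)$ is a power series in $\hbar$. For each value of $\pi_*\beta$ its
coefficients are Laurent polynomials. The coefficients of $w_\vmu$ in its expansion in
$\hbar$ are Laurent polynomials divided by powers of the $1-x_l/x_k$. Hence
$\cF_{g,\gamma}$ is of the same form. It is symmetric, because permuting the $x_l$
together with the $\mu^l$ preserves $w_\vmu$ and $p_n(\vmu)$.

Fix $k<l$, and give weight one to both $\hbar$ and $1-x_l/x_k$. The factors of positive
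weight in the denominator of $w_\vmu$ are the $2|\vmu|$ diagonal factors and the
$2(|\mu^k|+|\mu^l|)$ factors indexed by $(k,l)$ and $(l,k)$. So $w_\vmu$ has weight at
least $-4|\vmu|$. A product of factors $w_\vmu$ can contribute to $\gamma$ in
\eqref{eqn:Log} only if its total number of boxes is at most $n$. For $n\ge1$ the
coefficient of $\hbar^{2g-2}$ therefore has a pole of order at most $4n+2g-2$ along
$x_k=x_l$. For $n=0$ only $S(\emptyset)$ contributes.
\end{proof}

\subsection{The field theory limit}

\begin{proof}[Proof of Theorem \ref{thm:Limit}]
In \eqref{eqn:Log} make the substitution
$$\hbar\longmapsto\epsilon\hbar,\qquad
Q^\beta\longmapsto\epsilon^{\delta\cdot\pi_*\beta}\,t^{\pi_*\beta}\,e^{-\epsilon\,\xi\cdot\beta}.$$
We take limits separately in each coefficient of $t^\gamma$ and of a power of $\hbar$.
The coefficient of $(-\hbar^2)^{g-1}t^\gamma$ on the left becomes
$\epsilon^{2g-2+\delta\cdot\gamma}\cF_{g,\gamma}(\epsilon\xi)$.

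First consider $w_\vmu$. The factor $1-\chi_\square/y_f$ becomes
$\epsilon(a_l-m_f+\hbar c(\square))+O(\epsilon^2)$, and $1-q^hx_k/x_l$ becomes
$\epsilon(a_k-a_l+\hbar h)+O(\epsilon^2)$. There are $N_f|\vmu|$ factors of the first
kind in the numerator and $2N|\vmu|$ of the second kind in the denominator. The
resulting power of $\epsilon$ is cancelled by $Q^{|\vmu|B}$, since
$\delta\cdot C=2N-N_f$. So $w_\vmu$ tends to the summand of \eqref{eqn:Nek}, with $\fq$
replaced by $(-1)^\lambda t^{[C]}$.

Next consider the Wilson loops. Because $\sum_la_l=0$, we have
\begin{equation}\label{eqn:pn}
p_n(\vmu)=N+n^2\epsilon^2\Big(\frac12\sum_la_l^2+\hbar^2|\vmu|\Big)+O(\epsilon^3).
\end{equation}
Let $\omega_\beta$ be the value of
$\sum_nn^2\frac{\partial}{\partial p_n}\prod_iW_i^{\beta\cdot E_i}$ at
$p_1=p_2=\dots=N$. Then
$$W^\beta(\vmu)-W^\beta(\emptyset)=\epsilon^{\delta\cdot\pi_*\beta}\,t^{\pi_*\beta}
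\big(\epsilon^2\hbar^2|\vmu|\,\omega_\beta+O(\epsilon^3)\big).$$
This is multiplied in $S$ by $(-\epsilon^2\hbar^2)^{g-1}S_{g,\beta}$. Since $\delta$ is
nef, the product has a limit, which vanishes unless $g=0$ and
$\delta\cdot\pi_*\beta=0$. Hence
$$S(\vmu)-S(\emptyset)\longrightarrow-|\vmu|\,\Delta,\qquad
\Delta:=\sum_{\delta\cdot\pi_*\beta=0}S_{0,\beta}\,\omega_\beta\,t^{\pi_*\beta}.$$
The logarithm in \eqref{eqn:Log} therefore tends to $\log Z^{\Nek}(\fq)$, with
$\fq=(-1)^\lambda t^{[C]}e^{-\Delta}$.

It remains to deal with $S(\emptyset)$. Let $\mathcal S_{g,\gamma}(\xi)$ be the value of
the Laurent polynomial $\sum_{\pi_*\beta=\gamma}S_{g,\beta}W^\beta(\emptyset)$ at
$Q^\beta=e^{-\xi\cdot\beta}$. It is an entire function of $\xi$. Let $P_{g,\gamma}$ be
its Taylor polynomial of degree $2-2g$ at the origin, taken to be zero for $g\ge2$. Then
$$\epsilon^{2g-2+\delta\cdot\gamma}
\big(\mathcal S_{g,\gamma}(\epsilon\xi)-P_{g,\gamma}(\epsilon\xi)\big)\longrightarrow0,$$
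and the limit formula is proved.

Finally suppose that $N_f<2N$ and $\delta\cdot\gamma=0$. Then $\gamma-[C]$ is not
effective, so $\cF_{0,\gamma}=\mathcal S_{0,\gamma}$. Evaluate both sides at
$\xi=\epsilon E_1$ and compare coefficients of $\epsilon^2$. On the left we get
$$\frac12\sum_{\pi_*\beta=\gamma}\GW_{0,\beta}(E_1\cdot\beta)^2 .$$
On the right we use $E_1\cdot\beta^\perp=0$ and $\frac12\sum_l(E_1\cdot\ve_l)^2=1$. By
\eqref{eqn:pn} we get $\sum_{\pi_*\beta=\gamma}S_{0,\beta}\,\omega_\beta$. This proves
\eqref{eqn:Delta}.
\end{proof}

\subsection{The STU model}

Let $X$ be a smooth Weierstrass Calabi-Yau threefold over $\bP^1\times\bP^1$. Let $E_1$
be its zero section, with rulings $F_1$ and $B_1$, and let $e$ be the class of an
elliptic fibre. Contracting the ruling $F_1$ gives the case $N=2$, $N_f=\lambda=0$. Take
for $\delta$ four times the class of the $K3$ fibres containing $F_1$.

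Write $E_4E_6/\eta^{24}=\sum_nc_nz^n=z^{-1}-240-\cdots$ for the usual quotient of
modular forms. The genus zero Gopakumar-Vafa invariant of the class $iF_1+(i+j)e$ is
$-2c_{ij}$, where $ij$ is the product (see \cite{KMPS} and \cite[\S6.10]{KKRS}). This
class meets $E_1$ in $j-i$ points. With $s=t^{\pi_*e}$, formula \eqref{eqn:Delta} gives
$\fq=t^{[C]}\Theta(s)$, where
$$\Theta(s)=\prod_{i,j\ge0,\ i+j>0}(1-s^{i+j})^{-(i-j)^2c_{ij}}
=1-480s+113040s^2+\cdots .$$

Fix $g\ge0$, $k\ge1$ and $d\ge0$. By Corollary \ref{cor:Poles}, the invariant
$\GW_{g,\,kB_1+nF_1+de}$ is a polynomial in $n$ for large $n$. By Theorem
\ref{thm:Limit},
$$\GW_{g,\,kB_1+nF_1+de}=
\frac{\cF^{\Nek}_{g,k}(-\frac12,\frac12)\,[s^d]\,\Theta(s)^k}{(4k+2g-3)!}\;n^{4k+2g-3}
+O(n^{4k+2g-4}).$$
For example $\cF^{\Nek}_{0,1}(-\frac12,\frac12)=-2$. So for $g=0$, $k=1$ and $d=0,1,2$
the invariants grow linearly in $n$, with slopes $-2$, $960$ and $-226080$. The case
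$d=0$ is the asymptotic behaviour of the local surface predicted in \cite{KKV}. The
formula shows that the same instanton numbers govern the growth for every $d$.

\end{document}
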